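# The sharp threshold for consistent multiple change-point segmentation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fryzlewicz (2014) states that wild binary segmentation recovers the number and locations of the change-points of a noisy step function when $\kappa^2\delta\ge C\log T$. Here $\kappa$ is the smallest jump, $\delta$ the smallest spacing, and $C$ an unspecified constant. We find the exact threshold for this problem. If there are at most $(T/\delta)^{\beta+o(1)}$ change-points, it is
$$\kappa^2\delta=\max\{2(1+\sqrt\beta)^2,\ 16\beta\}\,\log(T/\delta).$$
One estimator attains it for every $\beta$, in near-linear time, without knowing $\kappa$, $\delta$ or $\beta$. It also localises every change-point at the optimal rate. A new estimator is needed, because we show that the 2014 theorem is false for the original algorithm.

## 1. Introduction

We observe $X_t=f_t+\xi_t$ for $t=1,\dots,T$. The $\xi_t$ are independent with $\mathbb E\exp(u\xi_t)\le\exp(u^2/2)$ for all real $u$. In all negative results they are standard normal.

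The signal is constant on each $(\eta_j,\eta_{j+1}]$, where $0=\eta_0<\eta_1<\dots<\eta_{N+1}=T$. Put $\delta_j=\eta_{j+1}-\eta_j$, $H(a,b)=ab/(a+b)$ and $\Lambda(x)=\sqrt{2\log x}$. For $1\le j\le N$ put
$$\kappa_j=|f_{\eta_j+1}-f_{\eta_j}|>0,\qquad d_j=\min(\delta_{j-1},\delta_j),\qquad E_j=\kappa_j\sqrt{H(\delta_{j-1},\delta_j)}.$$
The quantity $E_j$ is the *energy* of Verzelen et al. [12]. It satisfies $\kappa_j^2d_j/2\le E_j^2\le\kappa_j^2d_j$.

For an integer $\delta$, let $\mathcal F=\mathcal F(T,\delta,\kappa,S)$ be the class of signals with all $\delta_j\ge\delta$, all $\kappa_j\ge\kappa$, and $N\le S$. We compare constants in the regime
$$m=T/\delta\to\infty,\qquad 2\le S\le m,\qquad \frac{\log S}{\log m}\to\beta\in[0,1],\qquad \frac{\kappa^2\delta}{\log m}\to c. \tag{1}$$
Taking $S=m$ places no restriction on $N$.

### Previous results

Theorem 3.2 of Fryzlewicz [7] concerns wild binary segmentation (WBS). It asserts that if $\kappa^2\delta\ge C\log T$ and enough random intervals are drawn, then with probability $1-O(1/T)$,
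$$\hat N=N\quad\text{and}\quad\max_j|\hat\eta_j-\eta_j|\le C'\kappa^{-2}\log T. \tag{2}$$
Wang, Yu and Rinaldo [13] pointed out errors in its proof. Guarantees of this form were proved for modified algorithms in [1, 11, 13].

*Rates.* The optimal rates are known. Verzelen et al. [12] require $E_j^2\ge C\log(T/d_j)$ and obtain errors with exponential tails on the optimal scale $\kappa_j^{-2}$; see also Cho and Kirch [3]. Their constant is not sharp, and they raise the question of exact constants (arXiv version, §6.3).

*Constants.* Already for detecting one bump, $c\ge2$ is necessary [2, 5]. Frick, Munk and Sieling [6] give the sufficient condition $c>16$ for bounded $N$, with a larger constant for unbounded $N$.

The best constants I know are those of Jang and Walther [10]. They *detect* all change-points, each by a confidence interval, when to leading order
$$E_j\ge\Lambda(T/d_j)+\Lambda(N). \tag{3}$$
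They show that the resulting energy constants are optimal for detection: $\sqrt2$ for boundedly many changes and $2\sqrt2$ for equally spaced ones. Intervals of neighbouring changes may overlap, so detection does not by itself determine $N$. One can force disjointness by giving each change half of each adjacent segment, at the cost of a factor 2 in $c$.

| Threshold for $c$ on $\mathcal F$ | $\beta=0$ | general $\beta$ | $\beta=1$ |
|---|---|---|---|
| Detection, from (3) | 4 | $4(1+\sqrt\beta)^2$ | 16 |
| $\hat N=N$, from (3) on half-segments | 8 | $8(1+\sqrt\beta)^2$ | 32 |
| **$\hat N=N$, this paper (sharp)** | **2** | $\max\{2(1+\sqrt\beta)^2,16\beta\}$ | **16** |

### New results

Write $m_j=T/d_j$ and $n_j=\min(N,m_j)$.

**Theorem 1.** For each $\varepsilon\in(0,1]$ there are $C_\varepsilon,c_\varepsilon>0$ with the following property. Let $\alpha\in(0,1)$. The estimator of Section 2 uses only $X,\varepsilon,\alpha$ and takes $O_\varepsilon(T\log^2T)$ arithmetic operations. For every $f$ there is an event $\Omega$ with $\mathbb P(\Omega)\ge1-\alpha$ on which $\hat N\le N$. Suppose in addition that for every $1\le j\le N$,
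$$\kappa_j\sqrt{d_j}\ \ge\ (1+\varepsilon)\big(\Lambda(m_j)+\Lambda(n_j)\big)+C_\varepsilon\sqrt{\log(2/\alpha)}, \tag{A}$$
$$E_j\ \ge\ (1+\varepsilon)\,2\Lambda(n_j). \tag{B}$$
Then:

1. On $\Omega$ we have $\hat N=N$, $\hat\eta_1<\dots<\hat\eta_N$, and $\eta_{j-1}<\hat\eta_j<\eta_{j+1}$ for all $j$.
2. For every $j$ and $x>0$, $\ \mathbb P\big(\Omega\cap\{\kappa_j^2|\hat\eta_j-\eta_j|>x\}\big)\le4\exp(-c_\varepsilon x)$.

In particular, $\max_j\kappa_j^2|\hat\eta_j-\eta_j|\le c_\varepsilon^{-1}\log(4N/\alpha)$ with probability at least $1-2\alpha$. Taking $\alpha=1/T$ gives (2) under the assumption of [7]. Up to the factor $1+\varepsilon$ and the additive term, the detection condition (3) implies both (A) and (B).

**Theorem 2.** Assume (1), and let $c^*(\beta)=\max\{2(1+\sqrt\beta)^2,16\beta\}$.

1. Suppose $c>c^*(\beta)$. Fix $\varepsilon$ with $(1+\varepsilon)^2c^*(\beta)<c$, and let $\alpha\to0$ with $\log(1/\alpha)=o(\log m)$. Then eventually (A) and (B) hold throughout $\mathcal F$, so $\sup_{\mathcal F}\mathbb P(\hat N\ne N)\to0$.
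2. Suppose $c<c^*(\beta)$. Then every estimator satisfies $\liminf\sup_{\mathcal F}\mathbb P(\hat N\ne N)\ge1/2$. If $\beta>0$, the supremum tends to 1.

**Proposition 3.** Theorem 3.2 of [7] is false as stated. There are bounded signals with $N=2$, $\kappa=1$ and $\delta/\log T\to\infty$ for which WBS satisfies (2) with probability tending to 0. This holds for every $C'$, every threshold and every number $M\ge T$ of random intervals.

### Ideas and credit

We minimise the number of jumps under a multiscale constraint, as in [4, 6]. The scale calibration follows [5], and the weighted union bound over a sparse grid is in the spirit of [10]. Local re-estimation appears in [7, 12]. The boundary $(1+\sqrt\beta)^2$ is familiar from support recovery [8], and the value 16 at $\beta=1$ matches the detection lower bound of [10].

Two ingredients are new.

* **Pooling across a cut.** We add the squared residuals on the two sides of each proposed cut. A cut placed between two true changes weakens the evidence for each. Lemma 6 shows that the pooled evidence is still that of a whole change-point.
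* **Two thresholds.** Tests near a cut need to be valid only at about $N$ places, so they get a lower threshold. The high threshold is needed only for a change with a long flat stretch beside it. Such a change has energy close to $\kappa_j\sqrt{d_j}$.

## 2. The estimator

Set $\theta=1/\lceil12/\varepsilon\rceil$ and $L=16\theta^{-5}$. Identify $h\in\mathbb R^T$ with the function equal to $h_t$ on $(t-1,t]$. This is an isometry into $L^2(0,T]$. Intervals may have real endpoints.

A *mesh* is a number $g=T2^{-k}\ge1/L$ with $k\in\{0,1,\dots\}$. Its *blocks* are the intervals $((i-1)g,ig]$, $1\le i\le2^k$. Let $P_gh$ be the blockwise average of $h$, and let $I^g$ be the union of the blocks contained in an interval $I$. Define
$$D_g(h;I)=\min_{a\in\mathbb R}\|P_gh-a\|_{L^2(I^g)}.$$
This is a seminorm in $h$. It increases with $I$ and vanishes when $h$ is constant on $I$. For $1\le n\le\infty$ define the thresholds
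$$\lambda_g(n)=\Lambda\big(\min(n,T/g)\big)+\rho_g,\qquad \rho_g=2\sqrt L+\Lambda\big(4(k+1)^2/\alpha\big).$$

A triple of integers $0\le p\le t\le z\le T$ is *$n$-admissible* if $t=z$, or if the following two conditions hold for every mesh $g$:
$$D_g(X;I)\le\lambda_g(\infty)\quad\text{for all intervals }I\subset(t,z]\text{ with }|I|\le Lg, \tag{G}$$
$$D_g\big(X;(\max(p,t-Lg),t]\big)^2+D_g\big(X;(t,\min(z,t+Lg)]\big)^2\le\lambda_g(n)^2. \tag{L}$$

An *$n$-chain to $z$ with $k\ge0$ cuts* is a sequence
$$0=t_{-1}=t_0\le t_1\le\dots\le t_{k+1}=z$$
in which $(t_{i-1},t_i,t_{i+1})$ is $n$-admissible for $0\le i\le k$. For $z\ge1$ let $K_n(z)$ be the least such $k$. The triples $(t,t,t+1)$ are always admissible, so $K_n(1)=0$ and $K_n(z)\le2z$.

**Step 1 (count).** Let $\hat n$ be the least $n\in\{2,4,8,\dots\}$ with $K_n(T)+2\le n$. Put $\hat N=K_{\hat n}(T)$.

**Step 2 (bracket).** For $1\le j\le\hat N$ let $r_j=\max\{z:K_{\hat n}(z)\le j-1\}$. Let $r_j'$ be the same quantity for the time-reversed data, with the same $\hat n$. Put
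$$l_j=T-r'_{\hat N+1-j},\qquad w_j=\theta^2(r_j-l_j)/2.$$
If some $l_j>r_j$, or some $(l_j-w_j,r_j+w_j]\not\subset(0,T]$, or $\sum_j(r_j-l_j)>2T$, output the $r_j$ and stop.

**Step 3 (refine).** If $l_j=r_j$, put $\tilde\eta_j=r_j$. Otherwise let $\hat\mu_-$ and $\hat\mu_+$ be the means of $X$ on $(l_j-w_j,l_j]$ and $(r_j,r_j+w_j]$. Let $\tilde\eta_j$ minimise, over integers $t\in[l_j,r_j]$,
$$U(t)=\operatorname{sign}(\hat\mu_+-\hat\mu_-)\sum_{i=l_j+1}^t\Big(X_i-\frac{\hat\mu_-+\hat\mu_+}2\Big).$$
Output $\hat\eta_j=\min(\tilde\eta_j,\tilde\eta_{j+1}-1)$, where $\tilde\eta_{\hat N+1}=T$.

## 3. Proof of Theorem 1

### 3.1 The event $\Omega$ and the bound $\hat N\le N$

We use the following consequence of the main theorem of Hsu, Kakade and Zhang [9]. If a linear map $A$ has rank at most $r$ and operator norm at most 1, then for $u>0$,
$$\mathbb P\big(\|A\xi\|>\sqrt r+\sqrt{2u}\big)\le\exp(-u).$$
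For Gaussian noise this is ordinary Gaussian concentration.

Let $Q_g(I)=\|P_g\xi\|_{L^2(I^g)}$ and $I_{j,g}=(\eta_j-2Lg,\eta_j+2Lg]$. For each mesh, apply the inequality with $r=4L$ to two families:

* the $T/g$ runs of $4L$ consecutive blocks (truncated at $T$), at level $\Lambda(T/g)+\rho_g$;
* the $N+2$ intervals $I_{j,g}$, $0\le j\le N+1$, at level $\Lambda(N+2)+\rho_g$.

Since $\Lambda(xy)\le\Lambda(x)+\Lambda(y)$, each family has an exceedance with probability at most $\alpha/(4(k+1)^2)$. The total over both families and all $k$ is at most $\alpha\pi^2/12<\alpha$. Let $\Omega$ be the event that there is no exceedance.

Let $n^*$ be the least power of two with $n^*\ge N+2$. On $\Omega$,
$$Q_g(I)\le\lambda_g(\infty)\ \text{ whenever }|I|\le4Lg,\qquad Q_g(I_{j,g})\le\lambda_g(n^*)\ \text{ for }0\le j\le N+1. \tag{4}$$
Also, for disjoint intervals $I,I'\subset J$,
$$D_g(\xi;I)^2+D_g(\xi;I')^2\le Q_g(J)^2. \tag{5}$$

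Put $\eta_{-1}=0$. By (4) and (5), every true triple $(\eta_{j-1},\eta_j,\eta_{j+1})$, $0\le j\le N$, is $n^*$-admissible. Hence
$$K_{n^*}(\eta_j)\le j-1\qquad(1\le j\le N+1). \tag{6}$$
It follows that $\hat n\le n^*$. If $\hat n=n^*$, then $\hat N\le N$ by (6). If $\hat n<n^*$, then $\hat N\le\hat n-2<N$.

From now on assume $N\ge1$, (A) and (B).

### 3.2 Windows

For $1\le j\le N$ define
$$a_j=(1-\theta)\min(\delta_{j-1},d_j/\theta),\qquad b_j=(1-\theta)\min(\delta_j,d_j/\theta),$$
$$W_j(y)=(\eta_j-ya_j,\ \eta_j+yb_j],\qquad G_j=\kappa_j\sqrt{(1-\theta)H(a_j,b_j)}.$$
Both $a_j$ and $b_j$ lie in $[d_j/2,d_j/\theta]$. Let $g_j$ be the mesh with $\theta^2d_j/8<g_j\le\theta^2d_j/4$. It exists because $\theta^2/8\ge1/L$. Note that $Lg_j>2d_j/\theta^3$.

**Lemma 4.** Let $g$ be a mesh with $\theta^4d_j/8\le g\le g_j$. Then:

1. $D_g(f;W_j(y))^2\ge yG_j^2$ for $\theta\le y\le1$.
2. $G_j>2\lambda_g(n^*)$.
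3. If $\delta_{j-1}\ge d_j/\theta$, then $G_j>\lambda_g(\infty)+\lambda_g(n^*)$.

*Proof.* We have $2g\le\theta y\min(a_j,b_j)$. So the blocks inside $(\eta_j-ya_j,\eta_j]$ have total length $a'\ge(1-\theta)ya_j$, and those inside $(\eta_j,\eta_j+yb_j]$ have total length $b'\ge(1-\theta)yb_j$. On these two sets $P_gf$ takes two constant values differing by $\kappa_j$. Therefore $D_g^2\ge\kappa_j^2H(a',b')$. Part 1 follows because $H$ is increasing and homogeneous.

If $\max(\delta_{j-1},\delta_j)\ge d_j/\theta$, then $H(a_j,b_j)=(1-\theta)d_j/(1+\theta)$, which gives
$$G_j\ge(1-2\theta)\kappa_j\sqrt{d_j}. \tag{7}$$
Otherwise $G_j=(1-\theta)E_j$. In both cases $G_j\ge(1-2\theta)E_j$.

Next, $2^k=T/g\le8\theta^{-4}m_j$ and $n^*\le6N$. Hence
$$\lambda_g(\infty)\le\Lambda(m_j)+q,\qquad\lambda_g(n^*)\le\Lambda(n_j)+q,\qquad\text{where } q=\Lambda(8\theta^{-4})+\rho_g.$$
Since $k\le\log_2(8\theta^{-4}m_j)$, the contribution of $k$ to $\rho_g$ is $o(\Lambda(m_j))$ as $m_j\to\infty$. We may therefore fix $C_\varepsilon$, depending only on $\theta$, so that always
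$$q\le\theta\big(\Lambda(m_j)+C_\varepsilon\sqrt{\log(2/\alpha)}\big).$$
By (A), $q\le\theta\kappa_j\sqrt{d_j}\le\sqrt2\,\theta E_j$. Finally, $1/(1+\varepsilon)\le1-6\theta$. So (B) and (A) give, respectively,
$$2\lambda_g(n^*)\le(1-3\theta)E_j,\qquad\lambda_g(\infty)+\lambda_g(n^*)\le(1-4\theta)\kappa_j\sqrt{d_j}.$$
The first bound proves part 2. The second, with (7), proves part 3. ∎

### 3.3 A chain cannot skip a change-point

In this subsection we work on $\Omega$ and fix $n\le n^*$.

**Lemma 5.** If $(p,t,z)$ is $n$-admissible, then $(t,z]$ contains no window $W_j(1)$.

*Proof.* Suppose otherwise. Let $j$ be the least index with $W=W_j(1)\subset(t,z]$, and put $g=g_j$. Then $|W|\le Lg$ and $W\subset I_{j,g}$. By Lemma 4(1) and (4),
$$D_g(X;W)\ge G_j-\lambda_g(n^*). \tag{8}$$
If $\delta_{j-1}\ge d_j/\theta$, then (8) and Lemma 4(3) contradict (G).

Suppose instead that $\delta_{j-1}<d_j/\theta$. If $j=1$, then $\eta_j-t\le\delta_0$. If $j>1$, the window $W_{j-1}(1)$ ends before $z$, so minimality of $j$ gives
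$$t>\eta_{j-1}-a_{j-1}\ge\eta_{j-1}-\delta_{j-1}/\theta.$$
In both cases $\eta_j-t\le2\delta_{j-1}/\theta<2d_j/\theta^2$. Thus $\eta_j+b_j-t\le3d_j/\theta^2\le Lg$, and so $W\subset(t,\min(z,t+Lg)]$. Now (8) and Lemma 4(2) contradict (L). ∎

**Lemma 6.** Every $n$-chain with $k$ cuts satisfies $t_j<\eta_j+b_j$ for $1\le j\le\min(N,k+1)$.

*Proof.* Put $y_j=\min\{1,(\eta_j-t_{j-1})/a_j\}$. We prove the stronger statement
$$t_j<\eta_j+y_jb_j. \tag{9}$$
Suppose (9) first fails at $j$. Write $t=t_{j-1}$, $y=y_j$ and $\Delta=\delta_{j-1}$.

*The window to the right of $t$.* We have $\eta_j-t\ge\theta\Delta$. This is trivial for $j=1$, and follows from (9) at $j-1$ otherwise. Since $a_j\le\Delta$, we get $y\ge\theta$. The failure of (9) gives
$$W_j(y)\subset(t,t_j].$$
By Lemma 5, $y<1$, so $t=\eta_j-ya_j$. Since $y_1=1$, we also have $j\ge2$.

*The window to the left of $t$.* Because $a_j\le(1-\theta)\Delta$,
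$$t-\eta_{j-1}=\Delta-ya_j\ge\Delta\max(1-y,\theta).$$
Put $x=(t-\eta_{j-1})/b_{j-1}$. As $b_{j-1}\le\Delta$,
$$x\ge\theta,\qquad x+y\ge1. \tag{10}$$
Statement (9) at $j-1$ says that $x<y_{j-1}\le1$. Hence
$$W_{j-1}(x)\subset(t_{j-2},t].$$

*A common mesh.* We have
$$\theta\Delta\le\eta_j-t<a_j\le d_j/\theta,\qquad\theta\Delta\le t-\eta_{j-1}<b_{j-1}\le d_{j-1}/\theta.$$
So both $d_{j-1}$ and $d_j$ lie in $[\theta^2\Delta,\Delta]$. Let $g=\min(g_{j-1},g_j)$. Then $g>\theta^4\Delta/8$, so Lemma 4 applies with this mesh to both $j-1$ and $j$.

Moreover $Lg>2\Delta/\theta$, and both windows lie in $(\eta_{j-1}-\Delta/\theta,\eta_j+\Delta/\theta]$. They are therefore within distance $Lg$ of $t$, and they are contained in $I_{j,g}$.

*Pooling.* Consider (L) for the triple $(t_{j-2},t,t_j)$, in which $t<t_j$. By monotonicity of $D_g$, the triangle inequality, (4), (5) and Lemma 4(1), the square root of its left side is at least
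$$\sqrt{xG_{j-1}^2+yG_j^2}-\lambda_g(n^*).$$
By (10) this is at least $\min(G_{j-1},G_j)-\lambda_g(n^*)$. By Lemma 4(2) it exceeds $\lambda_g(n^*)\ge\lambda_g(n)$. This contradicts admissibility. ∎

Suppose $k=K_n(z)\le j-1$ for some $1\le j\le N$. Lemma 6 gives
$$z<\eta_{k+1}+b_{k+1}\le\eta_j+b_j<T.$$
Thus $K_n(T)\ge N$ for every $n\le n^*$. Together with §3.1, this yields $\hat N=N$ and $\hat n=n^*$.

The same inequality and (6) give $\eta_j\le r_j<\eta_j+b_j$. The blocks, the bounds (4) and the hypotheses are all invariant under time reversal. Therefore, on $\Omega$,
$$\eta_j-a_j<l_j\le\eta_j\le r_j<\eta_j+b_j\qquad(1\le j\le N). \tag{11}$$

### 3.4 Localisation

By (11), $r_j-l_j<2d_j/\theta$, so $w_j<\theta d_j$. Hence
$$(l_j-w_j,r_j+w_j]\subset(\eta_{j-1},\eta_{j+1}].$$
In particular, the algorithm does not stop at Step 2 on $\Omega$.

Fix $j$ and drop it from the notation. Put $\gamma=\theta^2/48$ and $h_0=x/\kappa^2$. Let $\Omega'$ be the event that
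$$\Big|\int_\eta^{\eta+h}\xi\Big|\le\gamma\kappa(|h|+h_0)\quad\text{for all real $h$ with }\eta+h\in[0,T].$$
By linear interpolation it suffices to check integer $h$. For each sign, the process $\exp(\pm2\gamma\kappa\sum_{i=1}^h\xi_{\eta+i}-2\gamma^2\kappa^2h)$ is a nonnegative supermartingale. So is its analogue to the left of $\eta$. The maximal inequality gives
$$\mathbb P(\Omega')\ge1-4\exp(-2\gamma^2x).$$

We claim that $|\tilde\eta-\eta|\le h_0$ on $\Omega\cap\Omega'$. This is clear if $r-l\le h_0$. Otherwise, the mean of the noise on each of $(l-w,l]$ and $(r,r+w]$ is at most
$$\frac{2\gamma\kappa(r-l+w+h_0)}w\le\frac{12\gamma\kappa}{\theta^2}=\frac\kappa4$$
in absolute value. So the sign in $U$ is the sign of the jump, and $(\hat\mu_-+\hat\mu_+)/2$ is within $\kappa/4$ of the true mid-level. Hence, for $t\in[l,r]$ with $|t-\eta|>h_0$,
$$U(t)-U(\eta)\ge\frac\kappa4|t-\eta|-\gamma\kappa(|t-\eta|+h_0)>0.$$
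This proves the claim.

It remains to check the final adjustment. On $\Omega$ we have $\tilde\eta_j\in(\eta_{j-1},\eta_{j+1})$ for all $j$. If $\hat\eta_j\ne\tilde\eta_j$, then $\eta_j\le\tilde\eta_{j+1}-1=\hat\eta_j<\tilde\eta_j$, so the adjustment reduces the error.

The output is also strictly increasing. Indeed, either $\hat\eta_{j+1}=\tilde\eta_{j+1}>\hat\eta_j$, or $\hat\eta_{j+1}\ge\eta_{j+1}>\hat\eta_j$. Both conclusions of Theorem 1 follow, with $c_\varepsilon=2\gamma^2$.

### 3.5 Running time

Fix $n$. Increasing $p$ or decreasing $z$ preserves admissibility of $(p,t,z)$. Let $Z(p,t)$ be the largest admissible $z$.

There are at most $2LT$ blocks over all meshes. After computing prefix sums of the block averages and of their squares, each $D_g$ costs $O(1)$. Condition (G) involves at most $2L^2T$ runs of blocks. One backward sweep over the violating runs gives, for every $t$, the largest $z$ satisfying (G). Condition (L) needs $O(L)$ evaluations per mesh. Each $Z(p,t)$ therefore costs $O_\varepsilon(\log T)$.

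Let $p(z)$ be the largest value of $t_k$ among shortest chains to $z$. Set $K_n(0)=-1$ and $p(0)=0$. Then
$$K_n(z)=\min\Big(\{K_n(t)+1:\ t<z\le Z(p(t),t)\}\ \cup\ \{K_n(t)+2:\ t<z\le Z(t,t)\}\Big),$$
and $p(z)$ is the largest $t$ attaining the minimum.

To see this, note that both options describe chains, the second by repeating $t$. Conversely, a shortest chain to $z$ has $t=t_k<z$. If its initial part is a shortest chain to $t$, then $t_{k-1}\le p(t)$ and the first option applies. If not, the second option uses no more cuts.

A heap of the currently available options evaluates this recursion in $O_\varepsilon(T\log T)$ operations. Step 1 tries $O(\log T)$ values of $n$, Step 2 needs one more pass, and Step 3 costs $O(T)$. This completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 2

**Part 1.** On $\mathcal F$ we have $m_j\le m$, $n_j\le S$, $\kappa_j^2d_j\ge\kappa^2\delta$ and $E_j^2\ge\kappa^2\delta/2$. Condition (A) eventually holds because $\sqrt c>(1+\varepsilon)\sqrt2(1+\sqrt\beta)$. Condition (B) eventually holds because $c/2>8(1+\varepsilon)^2\beta$.

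**Part 2.** Increasing $\kappa$ shrinks $\mathcal F$. We may therefore assume that $c$ is as close to $c^*(\beta)$ from below as we wish.

*A general bound.* Consider a prior $f=f^0+\sum_{i=1}^RB_i\phi_i$ with the following properties:

* the $B_i$ are independent Bernoulli$(p)$, with $p\le1/2$ and $\log(1/p)=O(\log m)$;
* the $\phi_i$ have disjoint supports and a common norm $\mu\asymp\sqrt{\log m}$;
* $N$ is an injective function of $\sum_iB_i$;
* $f\in\mathcal F$ with probability tending to 1.

Let $Y_i=\langle X-f^0,\phi_i\rangle/\mu$. Then $Y_i=\mu B_i+Z_i$ with $Z_i$ independent standard normal. Given $X$, the $B_i$ are independent, with log-odds
$$\log\frac p{1-p}+\mu Y_i-\frac{\mu^2}2.$$
Call $i$ *ambiguous* if this lies in $[0,1]$. Equivalently,
$$Y_i-\mu\in[u,u+1/\mu],\qquad\text{where } u=\frac1\mu\log\frac{1-p}p-\frac\mu2.$$
The number $V$ of ambiguous indices is binomial. Since $u=O(\mu)$,
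$$\mathbb EV\ge Rp\,\mathbb P(Z_1\in[u,u+1/\mu])=Rp\exp(-u^2/2)\,m^{o(1)}. \tag{12}$$

An ambiguous $B_i$ has posterior variance at least $1/6$. Its posterior characteristic function therefore has modulus at most $\exp(-(1-\cos s)/6)$. Fourier inversion gives
$$\max_k\mathbb P\Big(\sum_iB_i=k\ \Big|\ X\Big)\le\frac1{2\pi}\int_{-\pi}^\pi\exp\big(-V(1-\cos s)/6\big)\,ds.$$
If (12) diverges, then $V\to\infty$ in probability, and the right side has expectation tending to 0. Every estimator then has $\mathbb P(\hat N=N)\to0$ under the prior, so $\sup_{\mathcal F}\mathbb P(\hat N\ne N)\to1$.

In the priors below, the cells are placed consecutively from the left. The signal is zero on the remainder, which has length at least $\delta$.

*Case $c^*(\beta)=16\beta$.* Take $R=\lfloor\min(S,m-1)/3\rfloor$ cells of length $3\delta$, and $p=1/2$. On the three thirds of cell $i$, let $f$ take the values
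$$0,\qquad2\kappa-\kappa B_i/2,\qquad2\kappa+\kappa B_i/2.$$
Then $N=2R+\sum_iB_i\le S$ and $f\in\mathcal F$. Here $\mu^2=\kappa^2\delta/2$ and $u=-\mu/2$. So (12) equals $m^{\beta-c/16+o(1)}$, which diverges.

*Case $c^*(\beta)=2(1+\sqrt\beta)^2$ with $\beta>0$.* Take $R=\lfloor(m-1)/2\rfloor$ cells of length $2\delta$, and $p=S/(8R)$. On the two halves of cell $i$, let $f$ take the values $0$ and $\kappa B_i$.

Then $N=2\sum_iB_i$ has mean $S/4$, so $\mathbb P(N>S)\to0$ by Chebyshev's inequality. Here $\mu^2=\kappa^2\delta$, and (12) equals
$$m^{\beta-\psi(c)^2/2+o(1)},\qquad\text{where }\psi(c)=\frac{\sqrt c}2-\frac{1-\beta}{\sqrt c}.$$
The function $\psi$ is continuous and strictly increasing, and $\psi(c^*(\beta))=\sqrt{2\beta}$. So the exponent is positive for $c$ slightly below $c^*(\beta)$.

*Case $\beta=0$.* Now $c<2$, and we use the classical bump argument [2, 5]. Compare $f=0$ with a single bump placed in a uniformly chosen cell of the preceding construction. These signals lie in $\mathcal F$ and have $N=0$ and $N=2$ respectively.

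The likelihood ratio is $\mathcal L=R^{-1}\sum_i\exp(\mu Y_i-\mu^2/2)$. Choose $s\in(0,1]$ with $(1+s)c<2$. The von Bahr–Esseen inequality states that $\mathbb E|\sum\zeta_i|^{1+s}\le2\sum\mathbb E|\zeta_i|^{1+s}$ for independent centred $\zeta_i$. It gives
$$\mathbb E_0|\mathcal L-1|^{1+s}\le4R^{-s}\exp\big(s(1+s)\mu^2/2\big)\to0.$$
So the total variation distance tends to 0, and the worst-case error is at least $1/2-o(1)$. ∎

## 5. Proof of Proposition 3

Let $T=2\nu+\delta$, with $\delta/\log T\to\infty$ and $\delta\le T^{1/3}$. Let $f$ equal $-1$ on $(0,\nu]$, $0$ on $(\nu,\nu+\delta]$, and $1$ afterwards. The assumptions of [7, Theorem 3.2] hold for large $T$. With $M=T^3$, for example, that theorem asserts (2) with probability tending to 1.

WBS first maximises the absolute CUSUM statistic over all drawn intervals and all splits. Let the maximum be attained on $(s,e]$ at the split $\hat b$. Either WBS stops with $\hat N=0$, or $\hat b$ is one of its estimates. It therefore suffices to show that the event
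$$\mathcal E=\{\operatorname{dist}(\hat b,\{\nu,\nu+\delta\})\le C'\log T\}$$
has probability tending to 0.

Put $h=T^{0.6}$. With probability tending to 1, both of the following hold:

* All CUSUMs of $\xi$, and all normalised interval sums $|I|^{-1/2}\sum_I\xi_t$, are at most $\sqrt{8\log T}$ in absolute value. This is a union bound.
* Some drawn interval has its endpoints within $h$ of $0$ and of $T$. This holds because $Mh^2/T^2\to\infty$.

Work on this event. The long interval, split at $\nu$, has squared noiseless CUSUM $T-O(h)$. Since $\sqrt{T\log T}=o(h)$, the maximiser also has squared noiseless CUSUM at least $T-O(h)$. That quantity is at most $\sum_{s<t\le e}f_t^2\le e-s$. Hence $s=O(h)$ and $e=T-O(h)$, and the mean $\bar X$ of the data on $(s,e]$ is $O(h/T)$.

For $|b-\nu|\le2\delta$, the absolute CUSUM on $(s,e]$ equals $w(b)A(b)$, where
$$w(b)=\sqrt{\frac{e-s}{(b-s)(e-b)}},\qquad A(b)=-\sum_{t=s+1}^b(X_t-\bar X)=\frac T2+O(h).$$
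In this range $(\log w)'(b)=O(h/T^2)$. So on $\mathcal E$, maximality gives, for all $b\in[\nu,\nu+\delta]$,
$$A(b)\le A(\hat b)+O(\delta h/T).$$
Since $\delta h/T\to0$, it follows that $\sum_{t\le\hat b}X_t\le\sum_{t\le b}X_t+o(1)$, uniformly in such $b$.

The partial sums of $f$ are constant and minimal on $[\nu,\nu+\delta]$. Hence the random walk $\Sigma_b=\sum_{t\le b}\xi_t$ satisfies $\Sigma_{\hat b}\le\min_{[\nu,\nu+\delta]}\Sigma+o(1)$. Its oscillation within distance $C'\log T$ of $\nu$, or of $\nu+\delta$, is $O_P(\sqrt{\log T})=o_P(\sqrt\delta)$. Thus, on $\mathcal E$,
$$\delta^{-1/2}\Big(\min(\Sigma_\nu,\Sigma_{\nu+\delta})-\min_{[\nu,\nu+\delta]}\Sigma\Big)\le o_P(1).$$
By Donsker's theorem the left side converges in law to $\min(0,\mathsf B_1)-\min_{[0,1]}\mathsf B$, where $\mathsf B$ is a standard Brownian motion. This limit is almost surely positive. Hence $\mathbb P(\mathcal E)\to0$. ∎

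## 6. Scope

As in [7], the noise level is known, and exact recovery assumes that every change-point is strong enough. When weaker ones are present, Theorem 1 guarantees only $\hat N\le N$; the detection results of [10, 12] cover that setting. The boundary case $c=c^*(\beta)$ is not treated. The lower-order, localisation and running-time constants depend on $\varepsilon$ and have not been optimised for practical use.
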